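\documentclass{amsart}

\usepackage{amssymb}

\newcommand{\F}{{\bf F}}
\newcommand{\N}{{\bf N}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\PP}{{\bf P}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Bd}{\mathrm{Bd}}
\newcommand{\Cg}{\mathrm{Cg}}
\newcommand{\Mul}{\mathrm{Mul}}
\DeclareMathOperator{\dv}{div}

\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Hilbert's tenth problem for perfect closures]{Hilbert's tenth problem for the \\ perfect closure of a function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hilbert's tenth problem is undecidable over global function fields, but the classical proof needs a discrete valuation and does not pass to their perfect closures. We prove undecidability over the perfect closure of every function field of characteristic $p>0$, with no restriction on $p$ or on the field of constants.
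\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Davis, Putnam, Robinson and Matiyasevich (\cite{Mat}), no algorithm decides whether a polynomial with integer coefficients has a zero with coordinates in $\N=\{0,1,2,\dots\}$. If $L$ is a field containing $\F_p(t)$, then {\sl Hilbert's tenth problem over $L$} is the same question for polynomials with coefficients in $\F_p[t]$ and zeros in $L$. Pheidas \cite{Ph91} and Videla \cite{Vid} showed that it is undecidable over $\F_q(t)$. The subject of this note is the perfect field
$$\F_q(t)^{\perf}=\F_q(t,t^{1/p},t^{1/p^2},\dots),$$
and more generally the perfect closure $K^{\perf}$ of an arbitrary function field $K$ of characteristic $p>0$. In geometric terms, we ask whether one can decide if a variety over $K$ has a purely inseparable point. We will see that one cannot.

Here a {\sl function field} is a finitely generated extension of positive transcendence degree of some field of constants. For such fields themselves much is known, if coefficients in a suitable finitely generated subfield are allowed. After work of Kim and Roush \cite{KR}, Shlapentokh \cite{Sh96} and Eisentr\"ager \cite{Ei03}, undecidability was proved by Eisentr\"ager and Shlapentokh \cite{ES} for all function fields of characteristic $p$ that do not contain $\overline{\F}_p$. They single out function fields in one variable over an algebraically closed field as the main case left open. The method has two steps. One gives Diophantine definitions of the relation ``$y=x^{p^s}$ for some $s$'' and of a valuation ring, and then one recovers multiplication on the value group $\Z$ by an argument of Pheidas \cite{Ph87}.

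Eisentr\"ager \cite{Ei05} began to carry this method over to the perfect closure of a global field, by proving that its valuation rings are Diophantine when $p>2$. She later announced that the theory of $\F_p(t)^{\perf}$ is undecidable (\cite{Ei17}), and Shlapentokh and Springer \cite{SS} proved first-order undecidability for large classes of infinite algebraic extensions of $\F_p(t)$. As far as we know, Hilbert's tenth problem has remained open even for $\F_p(t)^{\perf}$. (The recent preprints \cite{PV} and \cite{ED} concern Diophantine sets in global function fields. We do not use them, and have not compared their methods with ours.)

\begin{remark}
The obstacle lies in the value group, which for the perfect closure is $\Z[1/p]$. Pheidas's argument determines a product from a congruence and an inequality. In $\Z[1/p]$ every congruence class is dense in the real line, so these data determine nothing. One has to bound denominators too, and a valuation ring gives no direct way of doing so. Derivations are of no help, since a perfect field of characteristic $p$ has none except zero.
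\end{remark}

We will not define any valuation ring. Instead, we bound the numerator and the denominator of a value simultaneously, using the curves
\begin{equation}\label{curve}
C_Q \ : \ (x-t^Q)\,y^\ell=x(x-t).
\end{equation}
Here $\ell\neq p$ is a fixed prime and $Q\equiv1 \bmod \ell$ is a variable power of $p$. These are variants of the Legendre curves with many explicit points studied by Ulmer \cite{Ul} and by Berger et al.\ \cite{BHP}. Descent on the Jacobian of $C_Q$ gives a Diophantine condition which forces the order of a function to be divisible by $\ell$ at all places not lying over $\PP^1(\F_Q)$. This property is unaffected by taking $p$-th roots, and the Hurwitz formula converts it into a bound on heights. The outcome is the following.

\begin{theorem}
Let $K$ be a function field in one variable over an algebraically closed field $k$ of characteristic $p>0$, and let $t\in K-k$. There is an algorithm which attaches to every $f\in\Z[X_1,\dots,X_n]$ a polynomial $f^*$ with coefficients in $\F_p[t]$, such that the following are equivalent:
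\begin{enumerate}
\item[(i)] $f$ has a zero with coordinates in $\N$;
\item[(ii)] $f^*$ has a zero with coordinates in $\F_p(t)$;
\item[(iii)] $f^*$ has a zero with coordinates in $K^{\perf}$.
\end{enumerate}
Hence Hilbert's tenth problem is undecidable over every field $L$ with $\F_p(t)\subseteq L\subseteq K^{\perf}$. In particular, it is undecidable over the perfect closure of every function field of positive characteristic.
\end{theorem}

For the last assertion, let $K_0/k_0$ be any function field of characteristic $p$, with transcendence basis $t=t_1,t_2,\dots,t_m$. Let $k$ be the algebraic closure of $k_0(t_2,\dots,t_m)$ in an algebraic closure of $K_0$, and put $K=kK_0$. Then $K/k$ is a function field in one variable, and $\F_p(t)\subseteq K_0\subseteq K_0^{\perf}\subseteq K^{\perf}$. So the theorem applies to every purely inseparable extension of $K_0$, finite or infinite. The trivial extension is allowed, so the case left open in \cite{ES} is covered as well.

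\section{Proof of the theorem}

Put $F=\F_p(t)$ and $\Omega=K^{\perf}$, and let $g$ be the genus of $K$. For $x\in K-k$ write $\deg x=[K:k(x)]$, and let $d=\deg t$. We fix a prime number
$$\ell>\max\{5,p,d\}.$$
A {\sl place} is a normalized valuation $w:K^*\rightarrow\Z$ which is trivial on $k$. It extends uniquely to $w:\Omega^*\rightarrow\Z[1/p]$. We write $x(w)\in\PP^1(k)$ for the value of $x$ at $w$, and $\ell\mid w(x)$ if $w(x)\in\ell\,\Z[1/p]$. Fix a zero $w_0$ of $t$ and put $e=w_0(t)$, so that $1\leq e\leq d$ and $\ell\nmid e$. We will do arithmetic through the homomorphism
$$v:=w_0/e \ : \ \Omega^*\longrightarrow\Lambda:=e^{-1}\Z[1/p],$$
which satisfies $v(t)=1$.

Every $x\in\Omega-k$ can be written as $x=x_0^{p^i}$ with $i\in\Z$ and $x_0\in K-K^p$. The extension $K/k(x_0)$ is then separable. If $m_w$ is its ramification index at $w$, the Hurwitz formula gives
\begin{equation}\label{hurwitz}
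\sum_w(m_w-1)\leq 2g-2+2\deg x_0.
\end{equation}

A {\sl Diophantine condition} is a finite system of polynomial equations over $\F_p[t]$ in which some variables are existentially quantified. It {\sl holds in} a field if these variables can be given suitable values in that field. An inequation $x\neq0$ is such a condition, namely $\exists x'\,(xx'=1)$, so we may use inequations and divide by non-zero variables. Each of the four propositions below has a part (a), which provides solutions in $F$, and a part (b), which restricts the solutions in $\Omega$. A statement is said to hold {\sl for sufficiently divisible $s$} if it holds for all positive multiples $s$ of some positive integer.

We begin with multiplication by powers of $p$.

\begin{proposition}\label{frob}
There is a Diophantine condition $\Fr(\tau;x,y)$ with the following properties.
\begin{enumerate}
\item[(a)] If $P\geq1$ is a power of $p$ with $P\equiv1\bmod\ell$, and $x\in F^*$, then $\Fr(t^P;x,x^P)$ holds in $F$.
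\item[(b)] If $\Fr(\tau;x,y)$ holds in $\Omega$, then $xy\neq0$, and there is $j\in\Z$ with $\tau=t^{p^j}$ and $v(y)=p^jv(x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose an odd prime $r$ so large that
\begin{equation}\label{r}
p^r-p-4g-5>r(p^{r/2}+1).
\end{equation}
Let $\mathcal I$ be the set of monic irreducible polynomials of degree $r$ over $\F_p$. Let $\Phi(x,y)$ be the following Diophantine condition: for each $h\in\mathcal I$ there is $z_h\neq0$ with $h(y)=h(x)z_h^\ell$. The next lemma adapts Pasten's definition of Frobenius orbits (\cite{Pa}) to $\ell$-th powers and to the field $\Omega$.

\begin{lemma}
If $\Phi(x,y)$ holds in $\Omega$, then either $x,y\in k$, or $y=x^{p^j}$ for some $j\in\Z$.
\end{lemma}

\begin{proof}
Suppose that $x$ and $y$ are not both constant. Then all $h(x)$ and $h(y)$ are non-zero, and for every place $w$ and every $h\in\mathcal I$ we have
\begin{equation}\label{share}
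\ell\mid w(h(x))\iff\ell\mid w(h(y)).
\end{equation}
This is all we will use. It is symmetric in $x$ and $y$. Since $h(x^p)=h(x)^p$, it is preserved when either of $x,y$ is replaced by its $p$-th power or $p$-th root. The same is true of the desired conclusion. So we may assume that $x\in K-K^p$, and that $y\in K$ is constant or has degree at most $n:=\deg x$.

The fibres of $x$ over $\F_{p^r}-\F_p$ contain $(p^r-p)n$ places, counted with multiplicity. By (\ref{hurwitz}), the ramified ones contribute at most $2\sum(m_w-1)\leq(4g+4)n$ to this count. Moreover, $y$ has at most $n$ poles. Hence there are at least $(p^r-p-4g-5)n$ places $w$ at which $y$ is regular and $x$ is unramified with value in $\F_{p^r}-\F_p$.

Let $w$ be such a place, and let $h\in\mathcal I$ be the minimal polynomial of $x(w)$. Then $w(h(x))=1$, so $h(y)$ vanishes at $w$ by (\ref{share}). Thus $y(w)$ and $x(w)$ are conjugate over $\F_p$, and $w$ is a zero of one of the $r$ functions
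$$y-x,\qquad y-x^{p^i},\qquad x-y^{p^i}\qquad(1\leq i\leq(r-1)/2).$$
Each of these either is zero or has at most $(p^{r/2}+1)n$ zeros. By (\ref{r}), one of them is zero.
\end{proof}

Now let $\Fr(\tau;x,y)$ be the conjunction of
$$xy\neq0,\qquad\Phi(t,\tau),\qquad\Phi(t^ix,\tau^iy)\quad(0\leq i\leq4).$$
For $u\in F$ and $h\in\mathcal I$ we have $h(u)\neq0$ and $h(u^P)=h(u)\cdot h(u)^{P-1}$. This proves (a).

Suppose that $\Fr(\tau;x,y)$ holds in $\Omega$. By the lemma, $\tau=t^P$ with $P=p^j$ and $j\in\Z$. Put $a=v(x)$ and $b=v(y)$. By the lemma again, there are integers $j_0,\dots,j_4$ such that
$$b+iP=p^{j_i}P\,(a+i)\qquad(0\leq i\leq4).$$
(If $t^ix$ and $\tau^iy$ are constant, both sides vanish for any $j_i$.) Thus $\Delta:=b-Pa$ equals $(p^{j_i}-1)P(a+i)$ for all $i$. Assume that $\Delta\neq0$. Then no $j_i$ is zero, and the five numbers
$$\frac1{p^{j_i}-1}=\frac{P(a+i)}{\Delta}$$
form a non-constant arithmetic progression. Three consecutive terms have the same sign. In view of the identity $1/(p^{-m}-1)=-1-1/(p^m-1)$, we obtain for either sign three distinct numbers of the form $1/(p^m-1)$, with $m\geq1$, in arithmetic progression. This is impossible, because they are positive and the largest is more than twice the middle one. So $\Delta=0$, which is (b).
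\end{proof}

The next step is the central one.

\begin{proposition}\label{descent}
There is a Diophantine condition $\Sigma(\tau;u)$ with the following properties.
\begin{enumerate}
\item[(a)] If $n\geq1$ and $n\equiv1\bmod\ell$, then $\Sigma(t^{p^s};t^n-1)$ holds in $F$ for sufficiently divisible $s$.
\item[(b)] Let $j$ be a non-zero integer and $Q=p^{|j|}$. If $\Sigma(t^{p^j};u)$ holds in $\Omega$, then $u\neq0$, and $\ell\mid w(u)$ for every place $w$ with $t(w)\notin\PP^1(\F_Q)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Sigma(\tau;u)$ say that $u\neq0$, and that there exist an element $z$ and two square matrices $X,Y$ of size $2\ell+1$ such that
\begin{equation}\label{matrices}
XY=YX,\qquad(X-\tau)Y^\ell=X(X-t),\qquad u=z^\ell\det(X-t).
\end{equation}

(a) For sufficiently divisible $s$, the number $Q=p^s$ is congruent to $1$ modulo $\ell$, and $\F_Q$ contains all $n$-th roots of unity of $\overline{\F}_p$. Let $C$ be the normal projective model over $F$ of the curve (\ref{curve}). The map $x:C\rightarrow\PP^1$ has degree $\ell$. It is totally and tamely ramified over the four distinct rational points $0,t,t^Q,\infty$, and \'etale elsewhere. So $C$ is smooth and geometrically irreducible of genus $\ell-1$. Let $O,T,T',I\in C(F)$ be the points above $0,t,t^Q,\infty$, in this order. The functions $x$ and $y$ are regular outside $\{T',I\}$, and $\varphi:=x-t$ has divisor $\ell(T-I)$.

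For $c\in\F_Q$ we have $c^\ell-t^Q=(c^\ell-t)^Q$. Therefore
$$P_c:=\bigl(c^\ell,\ c\,(c^\ell-t)^{(1-Q)/\ell}\bigr)$$
is a point of $C$ over $\F_Q(t)$. Put $D=\sum_cP_c$, where $c$ runs through the roots of $c^n=1$, counted with multiplicity. This divisor has degree $n$ and avoids $T,T',I$. It is invariant under the Galois group of $\F_Q(t)/F$, so it is defined over $F$. Since $\ell\nmid n$, the map $c\mapsto c^\ell$ permutes the roots, which all have the same multiplicity. Hence the value of $\varphi$ on $D$ is
$$\varphi(D)=\prod_c(c^\ell-t)=(-1)^n(t^n-1).$$

The divisor $D+(2\ell+1-n)O$ has degree $2\ell+1$, which exceeds twice the genus of $C$. By Riemann--Roch, its complete linear system has no base points. As $F$ is infinite, there is $\psi\in F(C)^*$ such that
$$D':=D+(2\ell+1-n)O+\dv\psi$$
is effective and avoids $T,T',I$. Then $\dv\psi$ also avoids these points, and Weil reciprocity gives
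$$\varphi(\dv\psi)=\psi(\dv\varphi)=\bigl(\psi(T)/\psi(I)\bigr)^\ell.$$
Since $\ell$ is odd and divides $2\ell+1-n$, it follows that $\varphi(D')\in(t^n-1)F^{*\ell}$.

The coordinate ring $A$ of the finite scheme $D'$ is a commutative $F$-algebra of dimension $2\ell+1$. Let $X$ and $Y$ be the matrices of multiplication by $x$ and $y$ in a basis of $A$. They satisfy the first two equations of (\ref{matrices}) with $\tau=t^Q$, and $\det(X-t)=N_{A/F}(\varphi)=\varphi(D')$. So the third equation, with $u=t^n-1$, has a solution $z\in F$.

(b) Let $\tau=t^{p^j}$, and take a solution of (\ref{matrices}) in $\Omega$ with $u\neq0$. All the elements involved lie in $K'=K^{1/p^i}$ for some $i$, and $K'$ is again a function field in one variable over $k$. Consider $(K')^{2\ell+1}$ as a module over the commutative algebra $K'[X,Y]$. Each composition factor is a finite field extension $K''=K'(x,y)$, on which $X$ and $Y$ act as multiplication by elements $x$ and $y$ with
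\begin{equation}\label{point}
(x-\tau)y^\ell=x(x-t).
\end{equation}
The determinant of $X-t$ is the product of the norms $N_{K''/K'}(x-t)$ over these factors. In particular $x\neq t$ in each of them.

Let $w$ be a place with $t(w)\notin\PP^1(\F_Q)$. Then $t$, $\tau$ and $t-\tau$ are units at $w$. The order of $N_{K''/K'}(x-t)$ at the place of $K'$ above $w$ is the sum of the orders $w''(x-t)$ at the normalized places $w''$ of $K''$ above $w$. So it suffices to show that $\ell$ divides each $w''(x-t)$, and we may assume that this number is not zero. If it is positive, then $x$ and $x-\tau$ are units at $w''$. If it is negative, then $x$ and $x-\tau$ have poles of the same order at $w''$. In both cases (\ref{point}) gives $w''(x-t)=\ell\,w''(y)$.
\end{proof}

\begin{remark}
The map $D\mapsto\varphi(D)$ modulo $\ell$-th powers is a component of the usual descent map on the Jacobian of a cyclic cover (cf.\ \cite{PS}), and (b) is the familiar fact that its image is unramified at places of good reduction. What we exploit is that the number of explicit points grows with $Q$ while the genus stays fixed. A product of arbitrarily many factors $c^\ell-t$ is thus certified by a fixed number of unknowns.
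\end{remark}

For a rational number $a/b$ in lowest terms, let $H(a/b)=\max\{|a|,|b|\}$ be its height. Fix an integer $\kappa$ with
$$2^{\kappa-1}\geq8\ell^2d^2(g+d).$$
We pass from proposition \ref{descent} to a bound on heights by the argument that proves the $abc$ theorem for function fields (cf.\ \cite{Mas}).

\begin{proposition}\label{height}
There is a Diophantine condition $\Bd(\tau;z)$ with the following properties.
\begin{enumerate}
\item[(a)] If $a\in\N$, then $\Bd(t^{p^s};t^a)$ holds in $F$ for sufficiently divisible $s$.
\item[(b)] Let $j$ be a non-zero integer and $Q=p^{|j|}$. If $\Bd(t^{p^j};z)$ holds in $\Omega$, then $z\neq0$ and $H(v(z))\leq Q^\kappa$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Bd(\tau;z)$ be the conjunction of
$$z\neq0,\qquad\Sigma(\tau;tz^\ell-1),\qquad\Sigma(\tau;t(tz)^\ell-1).$$
Then (a) follows from proposition \ref{descent}(a).

For (b), let $x$ be either $tz^\ell$ or $t(tz)^\ell$. Since $\ell\nmid e$, we have $w_0(x)\neq0$. So $x$ is not constant, and $x=x_0^{p^m}$ with $x_0\in K-K^p$ and $m\in\Z$. Let $S$ be the set of places with $t(w)\in\PP^1(\F_Q)$; it has at most $d(Q+1)$ elements. For $w\notin S$ we have $\ell\mid w(x)$ because $w(t)=0$, and $\ell\mid w(x-1)$ by proposition \ref{descent}(b). The integers $w(x_0)$ and $w(x_0-1)$ are then divisible by $\ell$ too. Thus every place outside $S$ at which $x_0$ takes one of the values $0,1,\infty$ has ramification index at least $\ell$. Together with (\ref{hurwitz}), this gives
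$$\deg x_0-(2g-2)\ \leq\ \#\{w: x_0(w)\in\{0,1,\infty\}\}\ \leq\ d(Q+1)+\frac3\ell\deg x_0.$$
As $\ell\geq7$, we get $\deg x_0\leq\mu:=4(g+d)Q$. In particular $|w_0(x_0)|\leq\mu$.

Put $\alpha=w_0(tz^\ell)$ and $\gamma=\ell e$. The two choices of $x$ show that
$$\alpha=p^ia,\qquad\alpha+\gamma=p^{i'}b,$$
where $i,i'\in\Z$, and $a,b$ are integers prime to $p$ of absolute value at most $\mu$. If $i<0$, then $i'=i$ and $\gamma p^{-i}=b-a$, so $H(\alpha)\leq2\mu$. If $i\geq0$, then $i'\geq0$ and $p^{\min(i,i')}$ divides $\gamma$. In this case one of the integers $\alpha$, $\alpha+\gamma$ has absolute value at most $\gamma\mu$. In both cases $H(\alpha)\leq2\gamma\mu$. Finally, $v(z)=(\alpha-e)/\gamma$ and $1+e\leq\gamma$, so
$$H(v(z))\leq\gamma H(\alpha)\leq2\gamma^2\mu\leq8\ell^2d^2(g+d)Q\leq Q^\kappa,$$
as required.
\end{proof}

We can now define products. As in Pheidas's work \cite{Ph87}, the starting point is the congruence $(P^a-1)/(P-1)\equiv a\bmod(P-1)$. The bound on heights takes the place of the ordering of $\Z$.

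\begin{proposition}\label{mult}
There is a Diophantine condition $\Mul(z_1,z_2,z_3)$ with the following properties.
\begin{enumerate}
\item[(a)] If $a,b\in\N$, then $\Mul(t^a,t^b,t^{ab})$ holds in $F$.
\item[(b)] If $\Mul(z_1,z_2,z_3)$ holds in $\Omega$, then $z_1z_2z_3\neq0$ and $v(z_3)=v(z_1)v(z_2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Cg(\sigma,\rho;x,y)$ say that $xy\neq0$ and that there are non-zero $u,u',x'$ with
$$\Fr(\sigma;u,u'),\qquad\Fr(\rho;x,x'),\qquad\Fr\Bigl(\sigma;\ \frac{yu'}{u},\ \frac{x'}{x}\cdot\frac{yu'}{u}\Bigr).$$
Put $N=4\kappa+1$. Let $\Mul(z_1,z_2,z_3)$ say that there are $\tau_1,\dots,\tau_N$ and $\rho$ with
\begin{gather*}
\tau_1\neq t,\qquad\Fr(\tau_1;\tau_i,\tau_{i+1})\quad(1\leq i<N),\qquad\Bd(\tau_1;z_i)\quad(1\leq i\leq3),\\
\Cg(\tau_N,\rho;t,z_1),\qquad\Cg(\tau_N,\rho;z_2,z_3).
\end{gather*}

(a) By proposition \ref{height}(a), there is a power $Q>1$ of $p$ with $Q\equiv1\bmod\ell$ such that $\Bd(t^Q;z)$ holds in $F$ for $z=t^a,t^b,t^{ab}$. Put $P=Q^N$, $R=P^a$, $\tau_i=t^{Q^i}$ and $\rho=t^R$. The conditions in the first line hold by proposition \ref{frob}(a) and the choice of $Q$.

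The integer $\lambda=(R-1)/(P-1)$ is congruent to $a$ modulo $P-1$. For $c\in\N$, take
$$x=t^c,\quad y=t^{ac},\quad u=t^{c(\lambda-a)/(P-1)},\quad u'=u^P,\quad x'=x^R.$$
Then $yu'/u=t^{c\lambda}$ and $x'/x=t^{c\lambda(P-1)}$. So $\Cg(t^P,t^R;t^c,t^{ac})$ holds in $F$, by proposition \ref{frob}(a). The cases $c=1$ and $c=b$ give the second line.

(b) By proposition \ref{frob}(b), we have $\tau_1=t^{p^j}$ with $j\neq0$, and $v(\tau_N)=P:=p^{jN}$. Put $Q=p^{|j|}$. By proposition \ref{height}(b), the $z_i$ are non-zero, and the rational numbers $n_i=v(z_i)$ have height at most $Q^\kappa$.

By proposition \ref{frob}(b) again, $\Cg(\tau_N,\rho;x,y)$ implies that $\tau_N=t^P$, that $\rho=t^R$ for some $R\in p^{\Z}$, and that
$$(R-1)\,v(x)=(P-1)\bigl(v(y)+(P-1)v(u)\bigr).$$
With $\lambda=(R-1)/(P-1)\in\Q$, the two instances of $\Cg$ therefore give
$$\lambda-n_1\in(P-1)\Lambda,\qquad\lambda n_2-n_3\in(P-1)\Lambda.$$
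Since $n_2\in\Lambda$, and $P$ is either $Q^N$ or $Q^{-N}$, it follows that
$$e^2(n_1n_2-n_3)\in(P-1)\Z[1/p]=(Q^N-1)\Z[1/p].$$
Multiplying $n_1n_2-n_3$ by the denominators of $n_1,n_2,n_3$ gives an integer $M$ with $|M|\leq2Q^{3\kappa}$. As $Q^N-1$ is prime to $p$, it divides $e^2M$ in $\Z$. But
$$|e^2M|\leq2d^2Q^{3\kappa}\leq Q^{4\kappa}<Q^N-1.$$
So $M=0$, that is, $n_3=n_1n_2$.
\end{proof}

It remains to assemble the polynomial $f^*$.

\begin{proof}[End of the proof of the theorem]
We first bridge the gap between $\N$ and $\Lambda$. For every prime $q$, the ring $\Z_{(q)}$ of rational numbers with denominator prime to $q$ is Diophantine in $\Q$ (J.~Robinson \cite{Rob}; see also \cite{Ei05}, Theorem 3.1). By Lagrange's four square theorem, so is the set of non-negative rational numbers. Hence there is a finite system $G(X;Y_1,\dots,Y_m)$ of polynomial equations over $\Z$ such that, for $a\in\Q$, the system $G(a;Y)$ has a rational solution exactly when $a\geq0$ and the denominator of $a$ is prime to $pe$. For $a\in\Lambda$, this means that $a\in\N$.

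In $G$, substitute for each $Y_i$ an expression
$$\frac{U_i-V_i}{1+W_{i1}^2+W_{i2}^2+W_{i3}^2+W_{i4}^2}$$
in new variables, clear denominators, and call the result $G'$. These denominators do not vanish at rational points, and every rational number is a value of such an expression at natural numbers. Given $f$, let $\mathcal S$ be the system consisting of $f(X_1,\dots,X_n)=0$ and one copy of $G'$ for each $X_i$, with disjoint sets of auxiliary variables. If (i) holds, then $\mathcal S$ is solvable in $\N$. If $\mathcal S$ is solvable in $\Lambda$, then (i) holds.

Write each equation of $\mathcal S$ as an equality between two non-zero polynomials with coefficients in $\N$, and introduce a variable for each intermediate result in the evaluation of the two sides. This preserves both implications, and afterwards every equation has one of the forms
$$X_i=1,\qquad X_i=X_j,\qquad X_i+X_j=X_h,\qquad X_iX_j=X_h.$$
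Take a variable $z_i\neq0$ for each $X_i$, and replace these equations, respectively, by
$$z_i=t,\qquad z_i=z_j,\qquad z_iz_j=z_h,\qquad\Mul(z_i,z_j,z_h).$$
On writing out the quantified variables, we obtain a finite system $\mathcal S^*$ of polynomial equations over $\F_p[t]$. By proposition \ref{mult}(a), a solution $(a_i)$ of $\mathcal S$ in $\N$ gives a solution of $\mathcal S^*$ in $F$ with $z_i=t^{a_i}$. By proposition \ref{mult}(b), a solution of $\mathcal S^*$ in $\Omega$ gives the solution $(v(z_i))$ of $\mathcal S$ in $\Lambda$.

Since $\ell\nmid w_0(t)$, the element $t$ is not an $\ell$-th power in $\Omega$. So over any field between $F$ and $\Omega$, two equations $f_1=f_2=0$ are equivalent to the single equation $f_1^\ell-tf_2^\ell=0$. Repeating this turns $\mathcal S^*$ into one equation $f^*=0$. We have shown that (i) implies (ii) and that (iii) implies (i), and clearly (ii) implies (iii). The integers $\ell,r,\kappa$ and the system $G$ do not depend on $f$, so the map $f\mapsto f^*$ is computable.

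If $F\subseteq L\subseteq\Omega$, then $f^*$ has a zero over $L$ exactly when (i) holds, and by \cite{Mat} no algorithm decides this.
\end{proof}

\begin{remark}
The proof never has to recognize which elements of $\Omega$ lie in $K$. In particular, it does not show that $\F_p(t)$ is a Diophantine subset of its perfect closure, and we leave this question open. It uses the Frobenius map throughout, and so gives no information about ${\bf C}(t)$.
\end{remark}

\end{document}
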